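\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Q}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\cl}{\operatorname{cl}}

\title{Hamiltonian prisms and trestles of tough graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A graph is {\em $t$-tough} if at least $tk$ vertices must be deleted to leave $k\ge 2$ components. The {\em prism} over a graph $G$ is the Cartesian product $G\,\square\,K_2$, and a {\em $k$-trestle} of $G$ is a 2-connected spanning subgraph of maximum degree at most $k$. A Hamiltonian graph has a Hamiltonian prism and a 2-trestle. Chv\'atal conjectured that some constant toughness forces a Hamilton cycle. As relaxations, Kaiser, Ryj\'a\v{c}ek, Kr\'al', Rosenfeld and Voss conjectured that some constant toughness forces a Hamiltonian prism, and Tk\'a\v{c} and Voss conjectured the same for a $k$-trestle, for each $k\ge 3$. In this paper, we prove both relaxations: every 16-tough graph with at least two vertices has a Hamiltonian prism, and every 900-tough graph with at least three vertices has a 3-trestle. The first result is a special case of a theorem on signed graphs, proved with the cycle-tree construction that Wu and Ye used for circuit covers.
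\end{abstract}

\section{Introduction}

Let $G$ be a finite simple graph, and let $\omega(G)$ be the number of its components. For a real number $t>0$, the graph $G$ is {\em $t$-tough} if $|S|\ge t\,\omega(G-S)$ for every $S\subseteq V(G)$ with $\omega(G-S)\ge 2$. In particular, a $t$-tough graph is connected, and a complete graph is $t$-tough for all $t$. Every Hamiltonian graph is 1-tough. Much of the work on toughness (cf.~\cite{BBS}) is motivated by the following partial converse, proposed in 1973.

\begin{conjecture}[Chv\'atal \cite{Ch}]\label{conj:chvatal}
There is a constant $t$ such that every $t$-tough graph with at least three vertices is Hamiltonian.
\end{conjecture}

Bauer, Broersma and Veldman \cite{BBV} showed that such a constant cannot be smaller than $9/4$. On the positive side, toughness is known to force several weaker spanning structures. Win \cite{Win} proved that every 1-tough graph has a spanning tree of maximum degree at most three. A {\em 2-walk} is a spanning closed walk that visits each vertex at most twice.

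\begin{theorem}[Ellingham and Zha \cite{EZ}]\label{thm:EZ}
Every 4-tough graph has a 2-walk.
\end{theorem}

Hasanvand \cite{H1} later reduced the constant to 1, as conjectured by Jackson and Wormald \cite{JW}.

The {\em prism} over $G$ consists of two copies of $G$ and, for each $v\in V(G)$, a {\em vertical edge} joining the two copies of $v$. A graph with a Hamilton path and at least two vertices has a Hamiltonian prism, and a Hamilton cycle of the prism projects to a 2-walk. Neither implication can be reversed \cite{KRKRV}. So the following conjecture lies between Theorem~\ref{thm:EZ} and Conjecture~\ref{conj:chvatal}.

\begin{conjecture}[Kaiser, Ryj\'a\v{c}ek, Kr\'al', Rosenfeld and Voss \cite{KRKRV}]\label{conj:prism}
There is a constant $t$ such that every $t$-tough graph with at least two vertices has a Hamiltonian prism.
\end{conjecture}

Examples in \cite{KRKRV} show that $t\ge 9/8$ is necessary. The conjecture has been verified in special classes. For instance, Ellingham, Salehi Nowbandegani and Shan \cite{ESS} proved that $t=1/2$ suffices for $P_4$-free graphs.

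Another relaxation keeps the 2-connectivity of a Hamilton cycle and allows larger degrees. A {\em $k$-trestle} is a 2-connected spanning subgraph of maximum degree at most $k$. Conjecture~\ref{conj:chvatal} is the excluded case $k=2$ of the next statement.

\begin{conjecture}[Tk\'a\v{c} and Voss \cite{TV}]\label{conj:trestle}
For each $k\ge 3$, there is a constant $t_k$ such that every $t_k$-tough graph with at least three vertices has a $k$-trestle.
\end{conjecture}

The closest general results that we know are due to Hasanvand \cite{H2,H3}. He showed that sufficiently tough graphs have spanning subgraphs, and also bipartite spanning subgraphs, of bounded degree with many edge-disjoint spanning trees. Already for two trees, the degree bounds there exceed three. To our knowledge, Conjecture~\ref{conj:prism} and the strongest case $k=3$ of Conjecture~\ref{conj:trestle} have remained open. Our main result settles the first.

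\begin{theorem}\label{thm:main}
Every 16-tough graph with at least two vertices has a Hamiltonian prism.
\end{theorem}

The proof of Theorem~\ref{thm:EZ} joins the cycles of a 2-factor in a tree-like way. The resulting subgraph has a Hamiltonian prism if these cycles are even, but a 2-factor comes with no control of parity. We obtain this control from a construction of Wu and Ye \cite{WY} for circuit covers of cubic signed graphs. They switch to a signature with the fewest negative edges and take a spanning tree of positive edges. A sum of fundamental cycles then gives disjoint cycles through a prescribed set of edges, and a minimal connected subgraph containing them is what they call a cycle-tree. We apply these steps to a union of long paths and a matching, and we prescribe the edges of a second tree in place of the negative edges. The argument works for every signature, as shown in Theorem~\ref{thm:signed}.

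The same long paths, joined in a different way, settle Conjecture~\ref{conj:trestle}.

\begin{theorem}\label{thm:trestle}
Every 900-tough graph with at least three vertices has a 3-trestle.
\end{theorem}

\section{Preliminaries}

Let $G$ be a $t$-tough graph. Whether or not $G-S$ is disconnected, we have
\begin{equation}\label{eq:tough}
\omega(G-S)-1\le |S|/t \qquad\text{for every } S\subseteq V(G).
\end{equation}
For an independent set $I$, let $N(I)$ be the set of vertices with a neighbor in $I$. If $|I|\ge 2$, then deleting $N(I)$ leaves at least $|I|$ components, so $|N(I)|\ge t|I|$. Hence $G$ has at least $2t+2$ vertices unless it is complete. A single vertex is either adjacent to all other vertices or separated from one of them by its neighbors. This gives the following observation.

\begin{observation}\label{ob:indep}
Let $G$ be a $t$-tough graph that is not complete. Then $|V(G)|\ge 2t+2$, and $|N(I)|\ge t|I|$ for every independent set $I$.
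\end{observation}

In this paper, a {\em cactus} is a connected graph of maximum degree at most three in which the cycles are pairwise vertex-disjoint and every vertex of degree three lies on a cycle. Unlike a cycle-tree of \cite{WY}, it may have vertices of degree one. Its relevance to prisms is known from the work of Paulraja \cite{Pa} and of \v{C}ada, Kaiser, Rosenfeld and Ryj\'a\v{c}ek \cite{CKRR}. We include the short proof.

\begin{lemma}[\cite{CKRR,Pa}]\label{lem:prism}
Let $H$ be a cactus with at least two vertices and no odd cycle. Then the prism over $H$ is Hamiltonian.
\end{lemma}

\begin{proof}
Each block of $H$ is an edge or an even cycle, and each vertex lies in at most two blocks. The prism over a block has a Hamilton cycle through all of its vertical edges, in which vertical and non-vertical edges alternate.

Add the blocks one at a time, so that each new block meets the union of the earlier ones in a single vertex $v$. We maintain a Hamilton cycle of the prism over this union that uses the vertical edge at every vertex lying in only one block so far. This cycle and the cycle of the new block meet exactly in the vertical edge at $v$ and its ends. Their symmetric difference is the next cycle.
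\end{proof}

A {\em signed graph} $(G,\sigma)$ is a graph with a {\em signature} $\sigma:E(G)\to\{-1,+1\}$. A cycle is {\em positive} if the product of the signs of its edges is $+1$. {\em Switching} at $U\subseteq V(G)$ reverses the signs of the edges with exactly one end in $U$. It does not change the set of positive cycles. The edges of any given forest can be made positive by switching.

A {\em path partition} of $G$ is a family $\Q$ of vertex-disjoint paths covering $V(G)$. A {\em link} is an edge of $G$ whose ends lie on different paths of $\Q$. We also regard the links as the edges of a loopless multigraph $G/\Q$ with vertex set $\Q$. A link {\em crosses} a partition of $\Q$ if it joins paths in different classes. The word {\em matching} always refers to a matching of $G$.

\begin{theorem}[Nash-Williams \cite{NW}, Tutte \cite{Tu}]\label{thm:trees}
A multigraph has $k$ edge-disjoint spanning trees if and only if, for every partition of its vertex set into $p$ classes, at least $k(p-1)$ edges join different classes.
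\end{theorem}

The next lemma is our form of the construction of Wu and Ye. For the all-negative signature, its first step is the maximum cut argument used in \cite{H3}. The use of two trees to obtain a connected even subgraph goes back to Jaeger \cite{Ja}.

\begin{lemma}\label{lem:cactus}
Let $(G,\sigma)$ be a signed graph with a path partition $\Q$. Suppose that there is a matching $M$ of links such that every partition of $\Q$ into $p$ classes is crossed by at least $4(p-1)$ edges of $M$. Then $G$ has a spanning cactus whose cycles are all positive.
\end{lemma}

\begin{proof}
Let $F$ be the union of the paths in $\Q$. Switch so that all edges of $F$ are positive and, subject to this, $M$ has as few negative edges as possible.

Consider a partition of $\Q$ into $p$ classes. Select each class independently with probability $1/2$, and switch at the set of all vertices on paths of the selected classes. The edges of $F$ and the non-crossing edges of $M$ keep their signs, while each crossing edge is negative afterwards with probability $1/2$. By the choice of the signature, at most half of the crossing edges of $M$ were negative. So at least $2(p-1)$ of them were positive. By Theorem~\ref{thm:trees}, $G/\Q$ has edge-disjoint spanning trees $T_1$ and $T_2$ consisting of positive edges of $M$.

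Now $T=F\cup T_1$ is a spanning tree of $G$. For $e\in T_2$, let $D_e$ be the unique cycle of $T+e$, and let $D$ be the symmetric difference of the cycles $D_e$. Then $T_2\subseteq D\subseteq F\cup T_1\cup T_2$. All degrees of $D$ are even, and $F\cup M$ has maximum degree at most three. Hence $D$ is a union of vertex-disjoint cycles, and all of their edges are positive.

The graph $F\cup D$ is connected because it contains $F\cup T_2$. Let $H$ be a minimal connected spanning subgraph of $F\cup D$ containing $D$. Every edge of $H$ outside $D$ is a cutedge, so the cycles of $H$ are exactly those of $D$. A vertex of degree three in $H$ is incident with an edge outside $F$, and therefore lies on a cycle of $D$. So $H$ is the required cactus.
\end{proof}

A matching can meet a path in many edges only if the path is long. We show next that toughness makes all paths long simultaneously.

\begin{theorem}\label{thm:paths}
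Let $\ell\ge 2$ be an integer, and let $G$ be an $(\ell-1)$-tough graph with at least $\ell$ vertices. Then $G$ has a path partition in which every path has at least $\ell$ vertices.
\end{theorem}

\begin{proof}
Call a nonempty set $Q\subseteq V(G)$ a {\em piece} if $G[Q]$ has a Hamilton path. A {\em terminal} of $Q$ is an end of some Hamilton path of $G[Q]$. A piece is {\em short} if it has fewer than $\ell$ vertices. Consider the partitions of $V(G)$ into pieces with the smallest number of short pieces, and suppose that this number is positive.

A {\em chain} in such a partition is a sequence $Q_1,\dots,Q_k$ of distinct pieces such that $Q_1$ is short and each $Q_j$ with $j\ge 2$ contains a neighbor of a terminal of some $Q_i$ with $i<j$. Choose the partition and the chain so that the vector
\[(|Q_1|,\dots,|Q_k|,0,\dots,0)\]
of length $|V(G)|$ is lexicographically largest.
\medskip

{\bf Claim.} {\sl
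{\rm (a)} Every neighbor of a terminal of any $Q_i$ lies in $Q_1\cup\dots\cup Q_k$.
{\rm (b)} Terminals of different pieces of the chain are not adjacent.
{\rm (c)} Every $Q_j$ has at most $2\ell-1$ vertices.}
\medskip

{\em Proof of Claim.} If (a) fails, the chain can be extended, which increases the vector.

If (b) fails for $Q_i$ and $Q_j$ with $i<j$, replace them by the piece $Q_i'=Q_i\cup Q_j$. If (c) fails for $Q_j$, then $j\ge 2$, and some $u\in Q_j$ is adjacent to a terminal of $Q_i$ with $i<j$. Deleting $u$ from a Hamilton path of $G[Q_j]$ leaves a component with at least $\ell$ vertices. Let $R$ be its vertex set. The rest of the Hamilton path is a path with end $u$, so $Q_i'=Q_i\cup(Q_j\setminus R)$ is a piece. Replace $Q_i$ and $Q_j$ by $Q_i'$ and $R$.

In both cases, $Q_i'$ properly contains $Q_i$ and the number of short pieces does not increase. If $i=1$ and $Q_1'$ is not short, this number decreases. Otherwise $Q_1,\dots,Q_{i-1},Q_i'$ is a chain with a larger vector. Either outcome is a contradiction, and the claim follows.
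\medskip

Fix a Hamilton path of each $G[Q_i]$. Suppose that exactly $a$ of these paths have two distinct nonadjacent ends, and let $S$ be the set of internal vertices of these $a$ paths. By (c), $|S|\le(2\ell-3)a$. Every other piece of the chain has at most two vertices or spans a cycle, so all of its vertices are terminals. Hence every vertex of the chain outside $S$ is a terminal.

If $a=0$, then (a) and (b) show that $Q_1$ is the vertex set of a component of $G$. This is impossible, since $G$ is connected and $Q_1$ is short. If $a\ge 1$, then (a) and (b) show that the $2a$ ends are isolated in $G-S$. Toughness gives $|S|\ge 2a(\ell-1)$, again a contradiction.
\end{proof}

\section{Prisms and trestles}

In this section, we use toughness to join the paths given by Theorem~\ref{thm:paths}. We begin with the matching required in Lemma~\ref{lem:cactus}.

For an edge set $L$ and a vertex set $X$ of a loopless multigraph $\Gamma$, let $L[X]$ be the set of edges of $L$ with both ends in $X$. Call $L$ {\em sparse} if $|L[X]|\le 4(|X|-1)$ for every nonempty $X$. For a partition $\X$ of $V(\Gamma)$, let $\Gamma/\X$ be obtained by identifying each class to a vertex and deleting loops.

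\begin{observation}\label{ob:glue}
Suppose that $|L[X]|=4(|X|-1)$ for every $X\in\X$, and let $B$ be the set of edges of $L$ joining different classes. Then $L$ is sparse if and only if every $L[X]$ with $X\in\X$ is sparse and $B$ is sparse in $\Gamma/\X$.
\end{observation}

Indeed, a union $Z$ of $q$ classes satisfies $|L[Z]|=4(|Z|-q)+|B[Z]|$, which gives necessity. Conversely, under the two conditions, a set $Z$ meeting exactly $q\ge 1$ classes satisfies $|L[Z]|\le 4(|Z|-q)+4(q-1)$.

The following proof is an exchange argument in the manner of Win \cite{Win} and of F\"urer and Raghavachari \cite{FR}. Ellingham and Zha \cite{EZ} used this method to join the components of a factor by one tree, and Hasanvand \cite{H2} developed it for several trees.

\begin{lemma}\label{lem:matching}
Let $G$ be a 16-tough graph, and let $\Q$ be a path partition in which every path has at least 16 vertices. Then there is a matching $M$ of links such that every partition of $\Q$ into $q$ classes is crossed by at least $4(q-1)$ edges of $M$.
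\end{lemma}

\begin{proof}
Let $M$ be a largest matching of links that is sparse in $G/\Q$. It suffices to show that
\begin{equation}\label{eq:full}
|M|=4(|\Q|-1),
\end{equation}
because at most $4(|\Q|-q)$ edges of $M$ lie within the classes of a partition into $q$ classes.

For $X\subseteq\Q$, let $V(X)$ be the set of vertices on the paths in $X$. Call $X$ {\em flexible} if $|M[X]|=4(|X|-1)$ and, for every $v\in V(X)$, there is a set $L$ of links with both ends in $V(X)$ such that
\begin{itemize}
\item $L$ is sparse and $|L|=4(|X|-1)$;
\item no edge of $L$ is incident with $v$;
\item $(M\setminus M[X])\cup L$ is a matching.
\end{itemize}
We call $L$ a {\em replacement} for $(X,v)$. A set consisting of one path is flexible, with $L=\emptyset$.

Choose a partition $\X$ of $\Q$ into flexible sets such that $p=|\X|$ is minimum. Let $B$ be the set of edges of $M$ crossing $\X$, and let $S\subseteq V(G)$ be the set of their ends. By Observation~\ref{ob:glue}, $B$ is sparse in $(G/\Q)/\X$.
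\medskip

{\bf Claim.} {\sl No edge of $G-S$ crosses $\X$.}
\medskip

{\em Proof of Claim.} Suppose that $uv$ is an edge of $G-S$ with $u\in V(X)$ and $v\in V(Y)$, where $X,Y\in\X$ are distinct. Obtain $M'$ from $M$ by exchanging $M[X]$ for a replacement for $(X,u)$, and $M[Y]$ for a replacement for $(Y,v)$. Since $V(X)$ and $V(Y)$ are disjoint, $M'$ is a matching. It covers neither $u$ nor $v$, because $u,v\notin S$. So $M'+uv$ is a matching larger than $M$, and hence is not sparse. By Observation~\ref{ob:glue}, $B+uv$ is not sparse in $(G/\Q)/\X$.

Let $\Z\subseteq\X$ be a minimal nonempty family of classes that spans more than $4(|\Z|-1)$ edges of $B+uv$, and let $Z$ be the union of these classes. Since $B$ is sparse in $(G/\Q)/\X$, we have $X,Y\in\Z$ and $|B[Z]|=4(|\Z|-1)$. It follows that $|M[Z]|=4(|Z|-1)$. We show that $Z$ is flexible. Let $w\in V(Z)$.

First assume that $w$ is an end of an edge $f\in B[Z]$. By the minimality of $\Z$, the set $B[Z]+uv-f$ is sparse in $(G/\Q)/\X$. So $L=M'[Z]+uv-f$ is sparse, by Observation~\ref{ob:glue} applied within $Z$. Moreover, $(M\setminus M[Z])\cup L=M'+uv-f$ is a matching that does not cover $w$. Hence $L$ is a replacement for $(Z,w)$.

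Otherwise, let $W\in\Z$ be the class with $w\in V(W)$. In $M[Z]$, exchange $M[W]$ for a replacement for $(W,w)$. The resulting set is sparse by Observation~\ref{ob:glue}, and it is a replacement for $(Z,w)$.

So $Z$ is flexible, and merging the classes of $\Z$ contradicts the minimality of $p$. This proves the claim.
\medskip

At most $|S|/16$ classes $X\in\X$ satisfy $V(X)\subseteq S$. By the claim, each remaining class contains a component of $G-S$. By (\ref{eq:tough}),
\[p-1\le \frac{|S|}{16}+\omega(G-S)-1\le\frac{|S|}{8}=\frac{|B|}{4}.\]
Therefore $|M|=4(|\Q|-p)+|B|\ge 4(|\Q|-1)$. Since $M$ is sparse, (\ref{eq:full}) follows.
\end{proof}

\begin{theorem}\label{thm:signed}
Let $(G,\sigma)$ be a signed graph such that $G$ is 16-tough. Then $G$ has a spanning cactus whose cycles are all positive.
\end{theorem}

\begin{proof}
If $G$ is complete, take a Hamilton path. Otherwise $G$ has more than 16 vertices by Observation~\ref{ob:indep}. Theorem~\ref{thm:paths} gives a path partition in which every path has at least 16 vertices. Apply Lemma~\ref{lem:matching} and then Lemma~\ref{lem:cactus}.
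\end{proof}

The main result follows by choosing the signature.
\medskip

\noindent{\bf Theorem~\ref{thm:main}.}
{\it Every 16-tough graph with at least two vertices has a Hamiltonian prism.}

\begin{proof}
Make every edge negative. Then a cycle is positive exactly when it is even. By Theorem~\ref{thm:signed}, the graph has a spanning cactus without odd cycles, and Lemma~\ref{lem:prism} applies.
\end{proof}

We now turn to trestles. In the subgraph $F\cup M$ used above, an edge of a path $Q$ may be a cutedge for two reasons: an end of $Q$ may meet no link, or $Q$ may be a cutvertex after the paths are contracted. We exclude both at once by choosing an independent set of a suitable matroid. The next lemma is a matroid form of a theorem of Haxell \cite{Hax}, and we prove it by her method. Results of this kind were obtained topologically by Aharoni and Berger \cite{AB}.

\begin{lemma}\label{lem:haxell}
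Consider a matroid on a finite set $E$ with rank function $r$. Let $V$ be a finite set, and assign to each $e\in E$ a set $R(e)\subseteq V$ of size one or two. Let $\rho$ be a positive integer, and suppose that
\[r(\{e\in E: R(e)\cap S=\emptyset\})\ge\rho-|S|/3\qquad\text{for every }S\subseteq V.\]
Then there is an independent set of $\rho$ elements whose sets $R(e)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Call an independent set a {\em packing} if its sets $R(e)$ are pairwise disjoint. Suppose that a largest packing has fewer than $\rho$ elements. For a largest packing $P$ and a sequence $e_1,\dots,e_k$ of elements, where $k\ge 0$, put $B_0=S_0=\emptyset$ and
\[\begin{aligned}
A_i&=\{f\in P: R(f)\cap R(e_i)\ne\emptyset\},\\
B_i&=B_{i-1}\cup A_i,\\
S_i&=S_{i-1}\cup R(e_i)\cup\bigcup_{f\in A_i}R(f).
\end{aligned}\]
The sequence is {\em admissible} if $R(e_i)\cap S_{i-1}=\emptyset$ and $e_i\notin\cl(P\setminus B_{i-1})$ for every $i$, where $\cl$ is the closure operator. In an admissible sequence, no $e_i$ belongs to $P$, the sets $A_i$ are pairwise disjoint, and so are the sets $R(e_i)$. In particular, $k\le|V|$. Choose $P$ and an admissible sequence so that $(|A_1|,\dots,|A_k|,\infty)$ is lexicographically smallest.

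Suppose that $A_i=\emptyset$ for some $i$. Since $P+e_i$ is not a packing, it contains a circuit $C$, and $e_i\in C$. As $e_i\notin\cl(P\setminus B_{i-1})$, the circuit meets $B_{i-1}$. Take the smallest $j<i$ with $C\cap A_j\ne\emptyset$, and let $f\in C\cap A_j$. Then $P'=P-f+e_i$ is a largest packing. Since $C$ avoids $B_{j-1}$,
\[\cl(P'\setminus B_{h-1})=\cl(P\setminus B_{h-1})\qquad\text{for }1\le h\le j.\]
Also, $R(e_i)$ is disjoint from $R(e_1),\dots,R(e_j)$. Hence $e_1,\dots,e_j$ is admissible for $P'$, with the sets $A_1,\dots,A_{j-1},A_j-f$. Its vector is smaller, a contradiction.

So every $A_i$ is nonempty, and $|S_k|\le\sum_i(2|A_i|+1)\le 3|B_k|$. The elements $e$ with $R(e)\cap S_k=\emptyset$ have rank at least $\rho-|B_k|>|P\setminus B_k|$. One of them lies outside $\cl(P\setminus B_k)$ and extends the sequence. This also makes the vector smaller, a contradiction.
\end{proof}

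Call an edge set $L$ of a loopless multigraph {\em $(2,3)$-sparse} if $|L[X]|\le 2|X|-3$ whenever $|X|\ge 2$. We use the rank formula for the planar rigidity matroid, in which parallel edges are parallel elements.

\begin{theorem}[Lov\'asz and Yemini \cite{LY}]\label{thm:LY}
The $(2,3)$-sparse sets are the independent sets of a matroid. The rank of an edge set $L$ is the minimum of $\sum_i(2|X_i|-3)$ over all partitions of $L$ into nonempty sets $L_i$, where $X_i$ is the set of vertices incident with $L_i$.
\end{theorem}

A $(2,3)$-sparse graph with $h\ge 3$ vertices and $2h-3$ edges is 2-connected. Otherwise its edges would lie within two sets of at least two vertices each that share one vertex, so there would be at most $2(h+1)-6$ edges. The counting in the next proof adapts the argument in \cite{LY} that 6-connected graphs are rigid.

\begin{lemma}\label{lem:rank}
Let $G$ be a 900-tough graph that is not complete, and let $\Q$ be a partition of $G$ into $h$ paths, each with between 8 and 15 vertices. For $S\subseteq V(G)$, let $r_S$ be the rank, in the rigidity matroid of $G/\Q$, of the set of links with no end in $S$. Then
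\[r_S\ge 2h-3-\frac{33}{100}|S|.\]
\end{lemma}

\begin{proof}
Call two paths of $\Q$ {\em neighbors} if they are joined by a link with no end in $S$. A path is {\em poor} if it has at most 20 neighbors. Let $b$ be the number of poor paths.
\medskip

{\bf Claim 1.} $b\le(1/8+21/585)|S|$.
\medskip

{\em Proof of Claim 1.} At most $|S|/8$ paths have all their vertices in $S$. Among the other poor paths, greedily select a fraction of at least $1/21$ so that no two are neighbors. Take a vertex outside $S$ on each selected path. These vertices form an independent set $J$. Every vertex of $N(J)\setminus S$ lies on a selected path or on a neighbor of one. By Observation~\ref{ob:indep},
\[900|J|\le|S|+21\cdot 15\,|J|.\]
So $|J|\le|S|/585$, which proves Claim~1.
\medskip

By Theorem~\ref{thm:LY}, the links with no end in $S$ have a partition $L_1,\dots,L_k$ such that $r_S=\sum_{i=1}^k(2|X_i|-3)$, where $X_i\subseteq\Q$ is the set of paths met by $L_i$. Let $\mu(Q)$ be the number of indices $i$ with $Q\in X_i$. Call $Q$ {\em shared} if $\mu(Q)\ge 2$, and let $s$ be the number of shared paths. Call an index $i$ {\em closed} if all paths in $X_i$ are shared, and let $a$ be the number of indices that are not closed.
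\medskip

{\bf Claim 2.} $3(a-1)\le|S|/300+s/20$.
\medskip

{\em Proof of Claim 2.} Let $S'$ consist of $S$ and all vertices on shared paths, so that $|S'|\le|S|+15s$. If $i$ is not closed, some non-shared path in $X_i$ contains an end of an edge of $L_i$, and this vertex is outside $S'$. Each link of $G-S'$ joins two non-shared paths in the same set $X_i$. So different indices give different components, and $a\le\omega(G-S')$. Claim~2 follows from (\ref{eq:tough}).
\medskip

Put $\alpha_i=2-3/|X_i|$ if $i$ is closed, and $\alpha_i=2$ otherwise. Then $\alpha_i\ge 1/2$ for all $i$, and $\alpha_i\ge 11/7$ if $|X_i|\ge 7$. Give each path $Q$ the charge $c(Q)=-2+\sum_{i:\,Q\in X_i}\alpha_i$. Then
\begin{equation}\label{eq:charge}
r_S-(2h-3)=\sum_{Q\in\Q}c(Q)-3(a-1).
\end{equation}

If $\mu(Q)=0$, then $Q$ is poor and $c(Q)=-2$. If $\mu(Q)=1$, then $c(Q)=0$. Every shared path has $c(Q)\ge -1$. Now let $Q$ be shared and not poor. If $\mu(Q)\ge 5$, then $c(Q)\ge 1/2$. If $\mu(Q)\le 4$, then some $X_i$ containing $Q$ has at least seven members, because $Q$ has at least 21 neighbors. In this case $c(Q)\ge 11/7+1/2-2=1/14$.

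It follows that the total charge is at least $s/14-2b$. By (\ref{eq:charge}) and the two claims,
\[(2h-3)-r_S\le 2b+\frac{|S|}{300}+\frac{s}{20}-\frac{s}{14}
\le\Big(\frac14+\frac{42}{585}+\frac1{300}\Big)|S|\le\frac{33}{100}|S|.\qedhere\]
\end{proof}

\medskip

\noindent{\bf Theorem~\ref{thm:trestle}.}
{\it Every 900-tough graph with at least three vertices has a 3-trestle.}

\begin{proof}
Let $G$ be such a graph. A complete graph with at least three vertices is Hamiltonian, so assume that $G$ is not complete. By Observation~\ref{ob:indep} and Theorem~\ref{thm:paths}, $G$ has a path partition in which every path has at least eight vertices. Choose one with the fewest paths. Then ends of different paths are not adjacent.

Whenever the two ends of one path are adjacent, add the edge between them. This gives a spanning subgraph $F$ of maximum degree two whose vertices of degree one form an independent set $I$ of $G$. Cut each of the original paths into subpaths with between 8 and 15 vertices. Let $\Q$ be the resulting path partition, and let $h=|\Q|$. Note that $h\ge 3$.

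We form a matroid with two kinds of elements. The first are the links $uv$ of $\Q$, with $R(uv)=\{u,v\}$, and they carry the rigidity matroid of $G/\Q$. The second are the ordered pairs $(v,w)$ such that $v\in I$ and $vw$ is a link, with $R(v,w)=\{w\}$. A set of pairs is independent if their first entries are distinct. Take the direct sum of these two matroids, and put $\rho=2h-3+|I|$.

For $S\subseteq V(G)$, let $I_S$ be the set of vertices $v\in I$ such that every neighbor of $v$ is in $S$ or on the same path of $\Q$ as $v$. The pairs $(v,w)$ with $w\notin S$ have rank $|I|-|I_S|$. By Observation~\ref{ob:indep}, $900|I_S|\le|S|+15|I_S|$. Together with Lemma~\ref{lem:rank}, this shows that the elements $e$ with $R(e)\cap S=\emptyset$ have rank at least
\[\rho-\Big(\frac{33}{100}+\frac1{885}\Big)|S|\ge\rho-\frac{|S|}3.\]
By Lemma~\ref{lem:haxell}, there is an independent set of $\rho$ elements with pairwise disjoint sets $R(e)$. It consists of a $(2,3)$-sparse set $M$ of $2h-3$ links and one pair $(v,w_v)$ for each $v\in I$. Let
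\[K=F\cup M\cup\{vw_v: v\in I\}.\]

Each vertex $x$ lies in $R(e)$ for at most one chosen element $e$. Apart from the edge given by that element, $x$ is incident with two edges of $F$ if $x\notin I$, and with one edge of $F$ and the edge $xw_x$ if $x\in I$. So $K$ has maximum degree at most three.

Since $M$ forms a 2-connected spanning subgraph of $G/\Q$, the graph $K$ is connected and no link is a cutedge of $K$. For the same reason, $K-V(Q)$ is connected for every $Q\in\Q$. Let $e$ be an edge of $K$ that is not a link. Then $e\in E(F)$, and $e$ is not a cutedge if it lies on a cycle of $F$. Otherwise $e$ belongs to a path $Q\in\Q$ inside a path component of $F$. Each end $v$ of $Q$ meets a link of $K$, which is either an edge of $F$ or the edge $vw_v$. So both components of $Q-e$ are joined to $K-V(Q)$, and again $e$ is not a cutedge.

Hence $K$ is 2-edge-connected. A cutvertex of a 2-edge-connected graph has degree at least four, so $K$ is a 3-trestle.
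\end{proof}

\section{Concluding remarks}

The two theorems apply to any class in which high connectivity implies high toughness. The following is one example.

\begin{proposition}
Let $r\ge 3$, and let $G$ be a graph with no induced $K_{1,r}$. If $G$ is $16(r-1)$-connected, then it has a Hamiltonian prism. If $G$ is $900(r-1)$-connected, then it has a 3-trestle.
\end{proposition}

\begin{proof}
Suppose that $G$ is $k$-connected and $G-S$ is disconnected. Each component of $G-S$ has at least $k$ neighbors in $S$, and each vertex of $S$ has neighbors in at most $r-1$ components. So $G$ is $k/(r-1)$-tough, and Theorems~\ref{thm:main} and~\ref{thm:trestle} apply.
\end{proof}

We have not tried to optimize the constants. By the examples in \cite{KRKRV} and Theorem~\ref{thm:main}, the toughness threshold for a Hamiltonian prism lies between $9/8$ and $16$. Our method does not prove Conjecture~\ref{conj:chvatal}. In Lemma~\ref{lem:cactus}, the subgraph $D$ may have many cycles and may miss most vertices of each path.

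Paulraja \cite{Pa} proved that every 2-connected bipartite graph of maximum degree at most three has a Hamiltonian prism. So a bipartite 3-trestle would give both of our conclusions at once. The trestle constructed above need not be bipartite, because switching whole paths does not control the signs of the edges $vw_v$. Is there a constant $t$ such that every $t$-tough graph with at least four vertices has a bipartite 3-trestle?

\begin{thebibliography}{99}

\bibitem{AB} R. Aharoni and E. Berger, The intersection of a matroid and a simplicial complex, {\em Trans. Amer. Math. Soc.} 358 (2006), 4895--4917.

\bibitem{BBS} D. Bauer, H. Broersma and E. Schmeichel, Toughness in graphs -- a survey, {\em Graphs Combin.} 22 (2006), 1--35.

\bibitem{BBV} D. Bauer, H. J. Broersma and H. J. Veldman, Not every 2-tough graph is Hamiltonian, {\em Discrete Appl. Math.} 99 (2000), 317--321.

\bibitem{CKRR} R. \v{C}ada, T. Kaiser, M. Rosenfeld and Z. Ryj\'a\v{c}ek, Hamiltonian decompositions of prisms over cubic graphs, {\em Discrete Math.} 286 (2004), 45--56.

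\bibitem{Ch} V. Chv\'atal, Tough graphs and Hamiltonian circuits, {\em Discrete Math.} 5 (1973), 215--228.

\bibitem{ESS} M. N. Ellingham, P. Salehi Nowbandegani and S. Shan, Toughness and prism-hamiltonicity of $P_4$-free graphs, {\em Discrete Appl. Math.} 284 (2020), 201--206.

\bibitem{EZ} M. N. Ellingham and X. Zha, Toughness, trees, and walks, {\em J. Graph Theory} 33 (2000), 125--137.

\bibitem{FR} M. F\"urer and B. Raghavachari, Approximating the minimum-degree Steiner tree to within one of optimal, {\em J. Algorithms} 17 (1994), 409--423.

\bibitem{H1} M. Hasanvand, Spanning trees and spanning closed walks with small degrees, {\em Discrete Math.} 345 (2022).

\bibitem{H2} M. Hasanvand, Spanning tree-connected subgraphs with small degrees, arXiv preprint.

\bibitem{H3} M. Hasanvand, Bipartite partition-connected factors with small degrees, arXiv preprint.

\bibitem{Hax} P. E. Haxell, A condition for matchability in hypergraphs, {\em Graphs Combin.} 11 (1995), 245--248.

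\bibitem{JW} B. Jackson and N. C. Wormald, $k$-walks of graphs, {\em Australas. J. Combin.} 2 (1990), 135--146.

\bibitem{Ja} F. Jaeger, A note on sub-Eulerian graphs, {\em J. Graph Theory} 3 (1979), 91--93.

\bibitem{KRKRV} T. Kaiser, Z. Ryj\'a\v{c}ek, D. Kr\'al', M. Rosenfeld and H.-J. Voss, Hamilton cycles in prisms, {\em J. Graph Theory} 56 (2007), 249--269.

\bibitem{LY} L. Lov\'asz and Y. Yemini, On generic rigidity in the plane, {\em SIAM J. Algebraic Discrete Methods} 3 (1982), 91--98.

\bibitem{NW} C. St. J. A. Nash-Williams, Edge-disjoint spanning trees of finite graphs, {\em J. London Math. Soc.} 36 (1961), 445--450.

\bibitem{Pa} P. Paulraja, A characterization of Hamiltonian prisms, {\em J. Graph Theory} 17 (1993), 161--171.

\bibitem{TV} M. Tk\'a\v{c} and H.-J. Voss, On $k$-trestles in polyhedral chordal graphs, {\em Discuss. Math. Graph Theory} 22 (2002), 193--198.

\bibitem{Tu} W. T. Tutte, On the problem of decomposing a graph into $n$ connected factors, {\em J. London Math. Soc.} 36 (1961), 221--230.

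\bibitem{Win} S. Win, On a connection between the existence of $k$-trees and the toughness of a graph, {\em Graphs Combin.} 5 (1989), 201--205.

\bibitem{WY} Y. Wu and D. Ye, Circuit covers of cubic signed graphs, arXiv:1609.03620, 2016.

\end{thebibliography}

\end{document}
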